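\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ebar}{\overline{\varepsilon}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sG}{\mathsf G}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbf H}
\newcommand{\Tu}{T^{\uparrow}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

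\title[Jack measures with arbitrary Fermi seas]{Local asymptotics of Jack measures with arbitrary Fermi seas from Ward identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the microscopic behavior of random partitions sampled from Jack measures $M(v,v)$, for every Jack parameter $\alpha>0$, every smooth symbol $v$, and every regular bulk point $c$. The profile near $c$ converges to a stationary process which depends on $(v,c)$ only through the Fermi sea $\{v>c\}$, a union of any number $g$ of arcs. For every $\alpha$, different values of $g$ give different processes. Jack measures therefore have infinitely many bulk universality classes at each density, and only the first is that of the Jack--Plancherel measure. We also prove that the height of the profile at $c$ is asymptotically Gaussian, with logarithmic variance proportional to $g$. The proofs rest on Ward identities for local observables, which we derive from the Nazarov--Sklyanin Lax operator.
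\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

\noindent Near a point of its limit shape, the boundary of a large Plancherel random Young diagram is described by the discrete sine process \cite{BOO,Jo}. Okounkov \cite{Ok} found a richer picture for Schur measures. Such a measure is specified by a function $v$ on the circle, and its local limit at $c$ is the determinantal process with kernel $\int_{\{v>c\}}e^{i(j-k)x}\frac{dx}{2\pi}$. This is a sine process when the \textit{Fermi sea} $\{v>c\}$ is a single arc, and a different process otherwise.

Jack measures \cite{BO} deform Schur measures by a parameter $\alpha=2/\beta$. Moll \cite{Mo} found their limit shapes and global Gaussian fluctuations. The usual routes to local statistics are not available: for generic $\alpha$ and $v$ there is no known determinantal structure, log-gas density, or matrix model. In this paper we prove that for all $\alpha$ and all smooth $v$,
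\begin{enumerate}
\item the profile has a local limit at each regular bulk point, determined by the Fermi sea,
\item its height at such a point is asymptotically Gaussian, and
\item Fermi seas with different numbers of arcs have different local limits.
\end{enumerate}

\subsection{Jack measures}
We use the conventions of \cite{Mo}. Fix $\ve_2<0<\ve_1$ and set
\[
\ebar=\ve_1+\ve_2,\qquad \hbar=-\ve_1\ve_2,\qquad \alpha=\ve_1/|\ve_2|.
\]
Let $\cF$ be the completion of $\mathbb C[\rho_1,\rho_2,\ldots]$ for the inner product with $\|1\|=1$ in which $\rho_{-k}=\hbar k\,\partial/\partial\rho_k$ is adjoint to $\rho_k$. Let $P_\lambda$ be the orthonormal basis of Jack polynomials with parameter $\alpha$ and power sums $\rho_k/|\ve_2|$. For a smooth real function $u=\sum\hat u_ke^{ikx}$ on $\mathbb T=\mathbb R/2\pi\Z$, let $\Upsilon_u$ be the normalization of $\exp(\sum_{k\ge1}\hat u_k\rho_k/\hbar k)$. The \textit{Jack measure with symbol $u$} is
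\[
\mathbb P_u(\lambda)=|\la P_\lambda,\Upsilon_u\ra|^2 .
\]
This is the measure $M(v,v)$ of \cite{Mo} with $V_k=\hat u_{-k}$. It does not depend on $\hat u_0$.

The box in row $i$ and column $j$ has content $c(\square)=\ve_1(j-1)+\ve_2(i-1)$. The \textit{profile} $f_\lambda$ \cite{Ke} has slopes $\pm1$ and equals $|y|$ for large $|y|$. Its local minima are the contents of the addable boxes, and its local maxima are the points $c(\square)+\ebar$ with $\square$ removable.

\subsection{Problem: local asymptotics of random profiles}
Fix $v$ of mean zero, sample $\lambda$ from $\mathbb P_{Nv}$, and let $N\to\infty$. After dividing all lengths by $N$, this is Regime II of \cite{Mo}. The limit shape of $f_\lambda(Nc)/N$ is $\mathbf f(c)=\int|v-c|\frac{dx}{2\pi}$.

\begin{problem}
What is the statistical behavior of $f_\lambda$ within a bounded distance of $Nc$?
\end{problem}

\begin{definition}
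A Fermi sea with $g\geq1$ arcs is a union $F\subset\mathbb T$ of $g$ disjoint open arcs with distinct endpoints $x_1,\ldots,x_{2g}$, listed in cyclic order. A number $c\in(\min v,\max v)$ is a regular bulk point if $v'\neq0$ on $\{v=c\}$.
\end{definition}

\noindent For the analytic symbols of \cite{Mo}, all but finitely many $c\in(\min v,\max v)$ are regular. If $\alpha$ is rational, all corners of $f_\lambda$ lie in a lattice $\ve_1\Z+\ve_2\Z=\varpi\Z$, and we let $U$ be uniform on $[0,\varpi]$ and independent of $\lambda$. This only randomizes the origin within one lattice cell. If $\alpha$ is irrational we set $U=0$.

\subsection{Results: local limits and their universality classes}

\begin{theorem}\label{T1}\textnormal{[First Main Result: Local Limits]}
For every $\ve_2<0<\ve_1$ and every Fermi sea $F$ there is a random $1$-Lipschitz function $\bH_F$ on $\mathbb R$, with stationary increments, with the following property. Let $v$ be any smooth real symbol of mean zero, and let $c$ be a regular bulk point with $\{v>c\}=F$. Then under $\mathbb P_{Nv}$, as $N\to\infty$,
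\begin{equation}\label{local}
f_\lambda(Nc+U+y)-f_\lambda(Nc+U)\ \longrightarrow\ \bH_F(y)
\end{equation}
in law, for the topology of locally uniform convergence in $y$.
\end{theorem}

\begin{theorem}\label{T2}\textnormal{[Second Main Result: Pointwise Gaussian Fluctuations]}
In this setting, if $F$ has $g$ arcs, then
\[
\frac{f_\lambda(Nc)-N\mathbf f(c)}{\sqrt{\log N}}\ \longrightarrow\ \mathcal N\Big(0,\frac{2g\hbar}{\pi^2}\Big)
\]
in law, jointly with \eqref{local}. The two limits are independent.
\end{theorem}

\begin{theorem}\label{T3}\textnormal{[Third Main Result: Distinct Universality Classes]}
If $F$ has $g$ arcs and total length $|F|$, then as $R\to\infty$,
\[
R\left(\int_{\mathbb R}\bH_F'(y)\,\frac{R\,dy}{\pi(y^2+R^2)}-\Big(1-\frac{|F|}{\pi}\Big)\right)\ \longrightarrow\ \mathcal N\Big(0,\frac{g\hbar}{2\pi^2}\Big)
\]
in law. In particular, the law of $\bH_F$ determines both $|F|$ and $g$.
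\end{theorem}

\noindent The Poissonized Jack--Plancherel measure has $v=2\cos x$, so its Fermi seas are single arcs. Its local limits are the $\beta$-analogs of the discrete sine process. By Theorem [\ref{T3}], for every $\alpha$, a Jack measure has one of these limits at a regular bulk point \textit{if and only if} its Fermi sea there is connected.

\subsection{Deformation of the symbol}
We never compute $\mathbb P_u(\lambda)$. Instead we put $u=N(v-c)$ and deform $u$ while keeping its zeros fixed. If the integral of $u$ between consecutive zeros is preserved, local expectations obey a heat equation up to a small error. To change these integrals, we concentrate part of $u$ into a Poisson kernel of quantized mass. As the kernel sharpens, an integer number of rows escapes to infinity without disturbing the observation window. The two moves together compare any two symbols with the same Fermi sea. In particular they compare $N$ with $2N$, which produces the limit.

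\subsection{Organization of the paper}
In \S[\ref{SLax}] we recall the Lax operator. In \S[\ref{SWard}] we derive the Ward identities and the heat equation. In \S[\ref{SRows}] we send rows to infinity. We prove Theorems [\ref{T1}] and [\ref{T2}] in \S[\ref{SProof}], and Theorem [\ref{T3}] in \S[\ref{SClasses}]. Earlier work is discussed in \S[\ref{SComments}].

\section{The Lax operator and coherent states}\label{SLax}

\noindent In this section we fix notation and state the results on Jack polynomials that we use.

\subsection{Spectral theory}
Write $z=e^{ix}$ and $D=-i\,d/dx$. Let $\Pi$ be the projection of $L^2(\frac{dx}{2\pi})$ onto the Hardy space $H^2$, let $T(u)f=\Pi(uf)$, and let $S=T(z)$. Let $q^\sharp$ be the Hilbert transform of $q$, with multiplier $-i\operatorname{sgn}k$, and put $|h|_{1/2}^2=\sum|k||\hat h_k|^2$. Inner products conjugate the first entry.

In $\cF\otimes H^2$ we identify $\Psi\in\cF$ with $\Psi\otimes1$, and $f\in H^2$ with $1\otimes f$. Let $\pi_0=1-SS^*$ be the projection onto $\cF$. Let $\cD$ be the total degree, with $\deg\rho_k=\deg z^k=k$. The \textit{Nazarov--Sklyanin Lax operator}
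\[
L=\ebar D+\sum_{k\ge1}(\rho_{-k}S^k+\rho_kS^{*k})
\]
is self-adjoint and commutes with $\cD$. Directly from the definition, for $k\geq1$,
\begin{equation}\label{basic}
S^*LS=L+\ebar,\qquad \pi_0LS^k\pi_0=\rho_k,\qquad \pi_0L^2\pi_0=\hbar\cD\pi_0 .
\end{equation}

\begin{theorem}\textnormal{[Nazarov--Sklyanin \cite{NS}, Mickler--Moll \cite{MM}]}
The space $\cF\otimes H^2$ is the orthogonal sum of the $L$-cyclic spaces $Z_\lambda$ generated by the $P_\lambda$. Each $Z_\lambda$ has a basis of eigenvectors $\psi_\lambda^\square$ with eigenvalues $c(\square)$, indexed by the addable boxes of $\lambda$. Moreover $\pi_0(y-L)^{-1}P_\lambda=\Tu_\lambda(y)P_\lambda$, where
\[
\Tu_\lambda(y)=\prod_{\square\ \mathrm{removable}}(y-c(\square)-\ebar)\Big/\prod_{\square\ \mathrm{addable}}(y-c(\square)).
\]
\end{theorem}

\noindent In particular $\|L\xi\|\lesssim\|\cD\xi\|$. The product formula gives
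\begin{align}
\Tu_{\lambda+\square}(y)/\Tu_\lambda(y)&=1+\frac{\hbar}{(y-c(\square)-\ve_1)(y-c(\square)-\ve_2)},\label{ratio}\\
\arg\big(-\Tu_\lambda(y+iR)\big)&=\frac12\int(1+f_\lambda'(y+t))\frac{R\,dt}{t^2+R^2}\qquad(y\in\mathbb R,\ R>0).\label{arg}
\end{align}
We also use Kerov's form of the Pieri rule \cite{Ke,La}: for $\nu=\lambda+\square$,
\begin{equation}\label{pieri}
\la P_\nu,\rho_1P_\lambda\ra^2=\tau^\uparrow\tau^\downarrow,\qquad
\tau^\uparrow=\operatorname{Res}_{c(\square)}\Tu_\lambda,\qquad
\tau^\downarrow=-\operatorname{Res}_{c(\square)+\ebar}\,(1/\Tu_\nu).
\end{equation}

\subsection{The shift adds a box}
The next lemma belongs to the theory developed by Mickler \cite{Mi}. We include a proof.

\begin{lemma}\label{Lshift}
$S\psi_\lambda^\square\in Z_{\lambda+\square}$.
\end{lemma}

\begin{proof}
Let $\nu=\lambda+\square$ and $\xi=S^*LP_\nu$. By \eqref{basic}, the space $S^*Z_\nu$ is $L$-invariant, and the Schur complement formula gives $1/\Tu_\nu(y)=y-\la\xi,(y-\ebar-L)^{-1}\xi\ra$. So the eigencomponents of $\xi$ have as eigenvalues the contents of the removable boxes of $\nu$, and the one at $c(\square)$ has squared norm $\tau^\downarrow$. The eigencomponent of $P_\lambda$ at $c(\square)$ has squared norm $\tau^\uparrow$. The two vectors share no other eigenvalue. Since $\la\xi,P_\lambda\ra=\la P_\nu,\rho_1P_\lambda\ra$, formula \eqref{pieri} is the equality case of the Cauchy--Schwarz inequality for these components. Hence $\psi_\lambda^\square\in S^*Z_\nu$. Finally, $SS^*Z_\nu\subset Z_\nu$.
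\end{proof}

A function $O$ of partitions acts on $\cF\otimes H^2$ as the scalar $O(\lambda)$ on $Z_\lambda$. This operator commutes with $L$ and $\pi_0$; it is not $O\otimes1$. Let $\nabla O$ act on $\psi_\lambda^\square$ as $O(\lambda+\square)-O(\lambda)$. Lemma [\ref{Lshift}] says that
\begin{equation}\label{shift}
OS=S(O+\nabla O),\qquad\text{and so}\qquad [O,S^l]=\sum_{n=1}^lS^n(\nabla O)S^{l-n}.
\end{equation}

\subsection{Coherent states}
The unitary $\cU_u=\exp\sum_{k\geq1}(\hat u_k\rho_k-\hat u_{-k}\rho_{-k})/\hbar k$ commutes with $S$, sends $1$ to $\Upsilon_u$, and satisfies
\[
K:=\cU_u^*(L+\hat u_0)\,\cU_u=L+T(u).
\]
For $|O|\le1$ put $E(u)=\E_u[O]$ and $O_u=\cU_u^*O\,\cU_u$. Let $\partial_h=\sum_kik\hat h_k\,\partial/\partial\hat u_k$. For real $h$, this is the derivative in $u$ along $h'$. With $\rho(h)=\sum_{k\ne0}\hat h_k\rho_k$ we have $\partial_hO_u=\frac i\hbar[O_u,\rho(h)]$. Therefore, for $k,l\ge1$,
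\begin{gather}
\partial_{z^k}E=\tfrac i\hbar\la1,O_u\rho_k\ra,\qquad \partial_{z^k}\partial_{z^l}E=-\hbar^{-2}\la1,O_u\rho_k\rho_l\ra,\label{derivs}\\
|\partial_hE|\lesssim|h|_{1/2},\qquad|\partial_{h_1}\partial_hE|\lesssim|h_1|_{1/2}|h|_{1/2}.\label{trivial}
\end{gather}

\section{Ward identities and the heat equation}\label{SWard}

\noindent Fix $R>0$. We call $O$ \textit{local} if $|O|\le1$ and $O(\lambda+\square)=O(\lambda)$ whenever $|c(\square)+\hat u_0|>R$. Then $Y=\cU_u^*(\nabla O)\cU_u$ commutes with $K$ and is supported on $|K|\le R$. Define
\[
\|\xi\|_*=\|\mathbf 1_{[-R,R]}(K)\xi\|.
\]
Throughout \S[\ref{SWard}]--\S[\ref{SProof}], constants may depend on $R$ but not otherwise on $O$. We take $O$ real in proofs; complex $O$ follow by linearity.

\subsection{Exact identities}
For a smooth function or differential operator $A$ on $\mathbb T$, and a bounded operator $X$, write
\[
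A^{[n]}=\Pi(Az^{-n}),\qquad J_X(A)=\sum_{n\ge1}\la u^{[n]},XA^{[n]}\ra .
\]

\begin{proposition}\label{PWard}
Let $O$ be real and local.
\begin{enumerate}
\item For real $h$, $\partial_hE=-\frac2\hbar\im J_Y(h)$.
\item For self-adjoint $X$ and symmetric $A$, $\im J_X(uA)=\im\sum_n\la u^{[n]},X(K-L)A^{[n]}\ra$.
\item Let $a$ be real, and put $b=ua$, $h=u^2a$, $q=h'/2u$ and $A=\frac12(D\circ a+a\circ D)$. Then
\begin{equation}\label{ward}
\partial_hE=-\ebar\,\partial_{q^\sharp}E-2\hbar\im\sum_{k,l\ge1}\hat b_{k+l}\,\partial_{z^k}\partial_{z^l}E-\tfrac2\hbar\im\big(J_{YK}(ua)-\ebar J_Y(uA)\big).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{basic} and \eqref{shift}, $[O,\rho_l]=\sum_{n=1}^l\pi_0LS^n(\nabla O)S^{l-n}\pi_0$ on $\cF$. Conjugate by $\cU_u$ and use $S^{*n}K1=u^{[n]}$ and $\rho_{-l}1=0$. For polynomials $\Psi\in\cF$ this gives
\begin{equation}\label{comm}
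\la1,O_u\rho_l\Psi\ra=\sum_{n=1}^l\la u^{[n]},Y(\Psi\otimes z^{l-n})\ra .
\end{equation}
The case $\Psi=1$ and \eqref{derivs} prove (1).

For (2), write $(uA)^{[n]}=T(u)A^{[n]}+\sum_{m\ge1}\la z^{-m},Az^{-n}\ra u^{[m]}$. The second term contributes $\sum_{m,n}\la z^{-m},Az^{-n}\ra\la u^{[n]},Xu^{[m]}\ra$, which is real. In the first term, $T(u)=K-L$.

For (3), apply (2) to $h=ub$ and use $Lb^{[n]}=\ebar Db^{[n]}+\sum_k\rho_k\otimes b^{[n+k]}$. With \eqref{comm} for $\Psi=\rho_k$, we get
\[
\im J_Y(h)=\im J_{YK}(b)-\ebar\im J_Y(D\circ b)-\im\sum_{k,l\geq1}\hat b_{k+l}\la1,O_u\rho_k\rho_l\ra .
\]
Now $D\circ b=uA-iq$. The functions $-iq$ and $q^\sharp$ have the same positive Fourier modes, so $J_Y(-iq)=J_Y(q^\sharp)$. Conclude by (1) and \eqref{derivs}.
\end{proof}

Part (2) has two consequences. First, for $X=Y$ or $X=YK$,
\begin{equation}\label{crude}
|\im J_X(uA)|\lesssim\sum_n\|u^{[n]}\|_*\big(\|A^{[n]}\|_*+\|LA^{[n]}\|_*\big).
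\end{equation}
Second, for real $b$ we have $\partial_{ub}E=-\frac2\hbar\im\sum_n\la u^{[n]},(YK-YL)b^{[n]}\ra$. Apply $\partial_{h_1}$ to this identity with $b$ fixed. This replaces $u^{[n]}$ by $(h_1')^{[n]}$, or replaces $Y$ and $YK$ by their commutators with $\frac i\hbar\rho(h_1)$. Writing $\|\xi\|_{**}=\|\xi\|_*+\|\rho(h_1)\xi\|_*$, we obtain for the fixed direction $h=ub$
\begin{equation}\label{crude2}
|\partial_{h_1}\partial_hE|\lesssim|h_1'b|_{1/2}+\sum_n\big(\|u^{[n]}\|_{**}+\|(h_1')^{[n]}\|_*\big)\big(\|b^{[n]}\|_{**}+\|Lb^{[n]}\|_{**}\big).
\end{equation}

\subsection{A spectral estimate}
Fix a Fermi sea $F$. Let $a_+(z)$ and $a_-(z)$ be the products of $1-e^{-ix_j}z$ over the left and right endpoints of its arcs, respectively. Put
\begin{equation}\label{pdef}
p=c_F\,\overline{a_+}\,a_-,\qquad c_F=-e^{i|F|/2}.
\end{equation}
An arc with midpoint $m$ and length $d$ contributes the factor $2\cos\frac d2-2\cos(x-m)$ to $-p$. So $p$ is a real trigonometric polynomial with $\{p>0\}=F$. Let $\cW_F$ be the convex cone of all $w$ for which $w/p$ is smooth and positive. It contains $v-c$ in Theorem [\ref{T1}]. A family in $\cW_F$ is \textit{bounded} if $(w/p)^{\pm1}$ is bounded in every $C^m$.

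\begin{lemma}\label{LWeg}
Let $w\in\cW_F$, let $x_0$ be a point with $w(x_0)\neq 0$, let $f\in H^2$ be smooth, and let $J\ge2$. There is a smooth $f_J\in H^2$ vanishing at $x_0$, with $\|f_J\|_{C^1}\lesssim J^2$, such that for $u=Nw+r$ and $\|\Psi\|\lesssim1$,
\[
\Psi\otimes f=N^{-1}K(\Psi\otimes f_J)+O\Big(J^{-1/2}+N^{-1}J^2\|(1+\cD)^{1/2}\Psi\|+N^{-1}\|rf_J\|\Big).
\]
The constants are linear in one $C^m$ norm of $f$, and polynomial in one $C^m$ norm of $(w/p)^{\pm1}$.
\end{lemma}

\begin{proof}
Write $w=p|k|^2$ with $k^{\pm1}\in H^2$ smooth. Put $\tilde f=T(1/\bar k)f$ and
\[
B=\prod_{j=0}^{2g}\frac{z-e^{ix_j}}{z-(1+J^{-1})e^{ix_j}},\qquad f_J=\frac{B\tilde f}{pk}\in H^2 .
\]
Then $\|f_J\|_{C^1}\lesssim J^2$, and $T(w)f_J-f=T(\bar k)((B-1)\tilde f)$ has norm $O(J^{-1/2})$. Since $NT(w)=K-L-T(r)$, it remains to bound $L(\Psi\otimes f_J)$. We use $\sum_k\|\rho_{-k}\Psi\|^2=\hbar\la\Psi,\cD\Psi\ra$. The annihilation part has squared norm at most $\hbar\|f_J\|_\infty^2\la\Psi,\cD\Psi\ra$. By the commutation relations and Cauchy--Schwarz, the creation part has squared norm at most $\hbar\sum_k(k\|\Psi\|^2+\la\Psi,\cD\Psi\ra)\|S^{*k}f_J\|^2$. Both parts, and $\ebar\Psi\otimes Df_J$, are $O(\|f_J\|_{C^1}\|(1+\cD)^{1/2}\Psi\|)$.
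\end{proof}

\subsection{The heat equation}
Fix smooth real functions $\chi_j$ with $\chi_j(x_l)=\delta_{jl}$, and put $\partial_j=\partial_{\chi_j}$.

\begin{proposition}\label{PHeat}
Let $u=Nw$ with $w\in\cW_F$, let $h=Nw^2a_0$ with $a_0$ smooth and real, and let $q=h'/2u$. For local $O$,
\begin{equation}\label{heat}
\partial_hE=-\ebar\sum_jq^\sharp(x_j)\,\partial_jE+\hbar\sum_jq(x_j)\,\partial_j^2E+O(N^{-1/5}).
\end{equation}
The constant is polynomial in finitely many $C^m$ norms of $(w/p)^{\pm1}$ and $a_0$. Moreover, for fixed smooth $h_1,h_2$,
\begin{equation}\label{cap}
\partial_{h_2}E\to0,\qquad\partial_{h_1}\partial_{h_2}E\to0\qquad(N\to\infty),
\end{equation}
uniformly in $O$, and uniformly over all $w$ for which these norms are at most a sufficiently small power of $N$.
\end{proposition}

\begin{proof}
Lemma [\ref{LWeg}] with $J=N^{2/5}$ gives $\|u^{[n]}\|_{**}\lesssim N^{4/5}n^{-2}$. Since $a=a_0/N$, the last term of \eqref{ward} is $O(N^{-1/5})$ by \eqref{crude}.

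If $h_2$ vanishes at every $x_j$, then $h_2=ub$ with $b=O(1/N)$ in $C^\infty$. By \eqref{crude} and \eqref{crude2}, both $\partial_{h_2}E$ and $\partial_{h_1}\partial_{h_2}E$ are $O(N^{-1/5})$, with constants linear in a $C^m$ norm of each $h_i$. Up to this error we may therefore replace any $\partial_{h_i}$ by $\sum_jh_i(x_j)\partial_j$.

The second-order term of \eqref{ward} equals $\hbar\sum_{k,l\in\Z}\hat\beta_{kl}\partial_{z^k}\partial_{z^l}E$ for the smooth kernel
\[
\beta(x,x')=\tfrac12\cot\tfrac{x-x'}2\,\big(b(x)-b(x')\big),\qquad b=wa_0 .
\]
This follows by summing a geometric series; the modes with $kl=0$ do not contribute. Since $\beta(x_j,x_l)=\delta_{jl}b'(x_j)=\delta_{jl}q(x_j)$, we obtain \eqref{heat}.

Finally, point evaluations are unbounded on $H^{1/2}$. So there are smooth functions with the same values as $h_2$ at the $x_j$ and with arbitrarily small $|\cdot|_{1/2}$. Now \eqref{cap} follows from \eqref{trivial}.
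\end{proof}

\section{Sending rows to infinity}\label{SRows}

\noindent The deformations in Proposition [\ref{PHeat}] preserve the integral of $u$ between consecutive zeros. In this section we change one of these integrals by a multiple of $|\ve_2|$.

\subsection{Poisson kernels of quantized mass}
For $s>0$ put $\zeta=e^{-s}$ and
\[
\sP_s=\frac{\sinh s}{\cosh s-\cos x}=\sum_k\zeta^{|k|}z^k,\qquad \sQ_s=\sP_s^\sharp=\frac{\sin x}{\cosh s-\cos x},\qquad\partial_s\sP_s=-\sQ_s'.
\]
Rotating the symbol does not change the measure, so assume $0\in F$. Let $\chi$ be a smooth cutoff supported in the arc containing $0$ and equal to $1$ near $0$. Let $w$ range over a bounded family in $\cW_F$ of functions which are constant on $\operatorname{supp}\chi$. Let $M\asymp N$ be an integer, and put
\[
W=Nw(0),\qquad\kappa=M|\ve_2|,\qquad\sigma=\kappa\sP_s,\qquad u_s=Nw+\sigma+\kappa\Big((1-\chi)\int_0^s\sQ_{s'}ds'\Big)'.
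\]
The last term is $O(Ns)$ in $C^\infty$ and vanishes near $0$. The difference $u_s-Nw$ has mean $\kappa$ and is supported in $\operatorname{supp}\chi$. For $s$ at most a small constant $s_0$ we have $u_s\in\cW_F$, and
\begin{equation}\label{path}
-s\,\partial_su_s=h',\qquad h=\kappa s\chi\sQ_s .
\end{equation}
Let $\Phi$ be a continuous function on $C([-R_0,R_0])$ with $|\Phi|\le1$. Define
\begin{equation}\label{Gdef}
\sG(u)=\E_u\,\Phi\Big(f_\lambda(\,\cdot-\hat u_0)-\int|u|\tfrac{dx}{2\pi}\Big).
\end{equation}
The observable is local with $R=R_0+\ve_1-\ve_2$. For $u=u_s$ it is a function $O$ of $\lambda$ which does not depend on $s$.

\begin{proposition}\label{PRows}
For each $\delta_0\in(0,1)$ there is $\delta>0$ such that $\sG(u_s)=\sG(Nw)+O(N^{-\delta})$ at $s=N^{-\delta_0}$, uniformly in $\Phi$.
\end{proposition}

\subsection{Proof of Proposition [\ref{PRows}]}
We follow $E$ as $s$ decreases to $0$ in Steps 1--5 below. Put $s_1=N^{-39/20}$, $\eta=\Pi\sigma$ and $K_0=L+T(W+\sigma)$.

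\subsubsection{\textbf{Step 1: Approximate inversion of $K_0$}}
Let $s_1\le s\le N^{-\delta_0}$. Define $\ell\asymp\sqrt s$ by $\cosh\ell=\cosh s+\frac\kappa W\sinh s$. Then
\[
W+\sigma=W\,\frac{\cosh\ell-\cos x}{\cosh s-\cos x},\qquad N\ell\gtrsim N^{1/40}.
\]
Put $e_m=\sum_{j\ge0}(\ell j)^me^{-\ell j}z^j$ and $B_m=\sum_{k\ge1}\ell(\ell k)^me^{-\ell k}\rho_k$. A \textit{monomial} $\Psi$ is a product of boundedly many $B_m$ with bounded indices. It has $\|\Psi\|\lesssim1$ and $\la\Psi,\cD\Psi\ra\lesssim\ell^{-1}$. We write $\xi\in\cV$ if $\xi$ is a combination of boundedly many $\Psi\otimes e_m$ with bounded indices and coefficients. Such $\xi$ have norm $O(\ell^{-1/2})$.

The class $\cV$ is preserved by $B_0$, $B_0^*$ and $\ell L$. For $\ell L$ this follows from
\[
\ell De_m=e_{m+1},\qquad \ell\sum_k\rho_k\otimes S^{*k}e_m=\sum_i\tbinom miB_i\otimes e_{m-i},\qquad\sum_k[\rho_{-k},B_i]z^k=\hbar e_{i+1},
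\]
and from the fact that $\ell e_ie_m$ is a bounded combination of $e_0,\ldots,e_{i+m+1}$.

For $k_y=(1-yz)^{-1}$ with $y=e^{-r}$, partial fractions give
\[
T(W+\sigma)k_y=W\,\frac{\cosh\ell-\cosh r}{\cosh s-\cosh r}\,k_y+\frac\zeta{\zeta-y}\,\eta .
\]
Take $r=\ell(1-t)$, so that $k_y=\sum_m t^me_m/m!$. On a small fixed disc in $t$, the two coefficients on the right are $Nt\,m_1(t)$ and $m_2(t)/\ell$, with $m_1^{\pm1}$ and $m_2^{\pm1}$ bounded and holomorphic. Comparing Taylor coefficients, we get
\[
\Psi\otimes\eta\in\ell\,T(W+\sigma)\cV,\qquad N\cV\subset T(W+\sigma)\cV.
\]
Substitute $T(W+\sigma)=K_0-L$ and iterate. Each iteration gains a factor $(N\ell)^{-1}$. So for every fixed $k$,
\begin{equation}\label{invert}
N\cV\subset K_0\cV+O(N^{-k}),\qquad\Psi\otimes\eta\in\ell K_0\cV+O(N^{-k}).
\end{equation}

\subsubsection{\textbf{Step 2: The range $s_1\le s\le N^{-\delta_0}$}}
Let $u=u_s$, and write $\nu$ for a sufficiently small negative power of $N$. Apply Lemma [\ref{LWeg}] with $x_0=0$. Since $\|x\sP_s\|\lesssim\ell$, we have $\|rf_J\|\lesssim N\ell J^2$. Taking $J$ to be a small power of $N$ gives $\|\Psi\otimes f\|_*\lesssim\nu$ for monomials $\Psi$ and for $f$ bounded in $C^\infty$.

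Write $u=W+\sigma+Nw_1$, where $w_1$ is bounded in $C^\infty$ and vanishes near $0$. Then $T(w_1)e_m$ is bounded in $C^\infty$, and $K_0=K-NT(w_1)$. Hence $\|K_0\xi\|_*\lesssim N\nu$ for $\xi\in\cV$. By \eqref{invert} and $u^{[n]}=\zeta^n\eta+Nw_1^{[n]}$,
\begin{equation}\label{small}
\|\xi\|_*\lesssim\nu\quad(\xi\in\cV),\qquad\|\Psi\otimes u^{[n]}\|_*\lesssim N\nu(\ell+n^{-2}).
\end{equation}

Write $f\in\mathcal T$ if $f$ is a bounded combination of the functions $(\ell D)^m\sP_\ell$ and $(\ell D)^m\sQ_\ell$, plus a function bounded in $C^\infty$. Then $f^{[n]}\in e^{-\ell n/2}\cV+O(n^{-3})$, with the remainder measured in $C^1$. Differentiating $\sP_\ell$ and $\sQ_\ell$ in $\ell$ shows that $\ell\sP_\ell^2$ and $\ell\sP_\ell\sQ_\ell$ lie in $\mathcal T$. Near $0$, $W/u=1-C_1\ell\sP_\ell$ with a bounded constant $C_1$. For $h$ as in \eqref{path}, the functions in Proposition [\ref{PWard}](3) are therefore
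\[
b=\frac{\kappa s}W\sQ_\ell+O(s),\qquad a\in\frac{\ell^2}N\mathcal T,\qquad q=-\frac s2\,\partial_s\log u=C_2\ell\sP_\ell+\frac s2\sP_s+O(s),
\]
with $C_2$ bounded and errors in $C^\infty$. Thus $q^\sharp=C_2\ell\sQ_\ell+h/2\kappa+O(s)$.

We have $A^{[n]}=\frac12(Da)^{[n]}-na^{[n]}$. So for both $a$ and $A$, the second factor in \eqref{crude} is $O(N^{-1}(e^{-\ell n/3}+n^{-2}))$. By \eqref{small}, the last term of \eqref{ward} is $O(\nu)$. The term $h/2\kappa$ in $q^\sharp$ is absorbed into the left side. Since the Fourier coefficients of $\sQ_\ell$ are geometric, the double sum factorizes, and \eqref{ward} gives
\[
|\partial_hE|\lesssim\nu+s+\max_{h_1,h_2\in\{\ell\sP_\ell,\,\ell\sQ_\ell\}}\big(|\partial_{h_2}E|+|\partial_{h_1}\partial_{h_2}E|\big).
\]
By \eqref{trivial}, replacing $h_2$ by $\chi h_2$ costs $O(\ell)$. Now $\chi h_2=u\tilde b$ with $\tilde b\in\frac\ell N\mathcal T$, so we may apply \eqref{crude} and \eqref{crude2} to $\tilde b$. Here $\rho(h_1)$ is a combination of $B_0$ and $B_0^*$, and $h_1'\in\mathcal T$. The second factors obey the same bound as before, so the sums are $O(\nu)$ by \eqref{small}. The function $h_1'\tilde b$ has $L^2$ norm $O(N^{-1}\ell^{-1/2})$ and $H^1$ norm $O(N^{-1}\ell^{-3/2})$. Altogether,
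\[
|s\,\partial_sE(u_s)|\lesssim\nu+\ell+(N\ell)^{-1}.
\]
The range of $\log s$ has length $O(\log N)$, so the total change of $E$ is $O(N^{-\delta})$. At $s=s_1$ we replace $u_s$ by $Nw+\sigma$, at a cost $O(Ns_1)$ by \eqref{trivial}.

\subsubsection{\textbf{Step 3: The measure $\mathbb P_\sigma$}}
For $u=Nw+\sigma$ we have $-s\partial_su=h'$ with $h=\kappa s\sQ_s$, and $h^{[n]}=-is\zeta^n\eta$. Proposition [\ref{PWard}](1), whose proof does not use locality, gives
\begin{equation}\label{birth}
-s\,\partial_sE=\frac{2s}\hbar\Big(\frac{\zeta^2}{1-\zeta^2}\la\eta,Y\eta\ra+N\operatorname{Re}\sum_n\zeta^n\la w^{[n]},Y\eta\ra\Big).
\end{equation}
In this step we use \eqref{birth} with the term $Nw$ omitted. It shows that the $\mathbb P_\sigma$-expectation of a bounded decreasing function of $\lambda$ decreases as $s$ decreases.

The symbol $\sigma$ is the specialization to $M$ variables equal to $\zeta$. Hence $\mathbb P_\sigma$ is supported on partitions with at most $M$ rows. In Steps 3 and 4, the spaces $Z_\lambda$ and the auxiliary functions of $\lambda$ below are transported by $\cU_\sigma^*$. These functions then commute with $K_0$ and satisfy \eqref{shift}. Let $\mathcal Z$ be the sum of the $Z_\lambda$ with at most $M$ rows. It contains $1$ and is preserved by $S^*$. For any $\lambda$ put
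\[
r_i=\ve_1\lambda_i+|\ve_2|(M-i+1),\qquad\mu(\lambda)=1-\prod_{i=1}^M\Big(1-\frac{|\ve_2|}{W+r_i}\Big).
\]
The function $\mu$ is decreasing, $\|\nabla\mu\|\lesssim N^{-2}$, and $\mu\asymp\sum_{i\le M}(W+r_i)^{-1}$. On $Z_\lambda\subset\mathcal Z$, the eigenvalues of $K_0-W$ are $0$ and some of the $r_i$. The product formula for $\Tu_\lambda$ gives
\begin{equation}\label{mu}
K_0\ge W\quad\text{and}\quad\pi_0(1-WK_0^{-1})\pi_0=\mu\pi_0\qquad\text{on }\mathcal Z.
\end{equation}
We claim that for $s\le s_1$ and every fixed $k$, with some constant $c_0>0$,
\begin{equation}\label{moments}
\E_\sigma\mu^k\lesssim N^{-39k/40},\qquad\E_\sigma\mu\lesssim Ns^{c_0/\log N}.
\end{equation}

By monotonicity it suffices to prove the first bound at $s=s_1$. For a monomial $\Psi$ we have $(K_0-W)\Psi=L\Psi+\Psi\otimes\eta$ and $L\Psi\in\cV$. By \eqref{invert}, this vector lies in $\ell K_0\cV$ up to any power of $N^{-1}$. Project onto $\mathcal Z$ and apply $\pi_0K_0^{-1}$. By \eqref{mu}, $\mu$ sends the projection of $\Psi$ to $\ell$ times the projection of a bounded combination of monomials, up to the same error. Iterating from $\Psi=1$ gives $\|\mu^k1\|\lesssim\ell^k$, as required.

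For the second bound let $\phi=\sum_{i\le M}\log(1+W/r_i)$. Then $W\mu\lesssim\phi\lesssim W\mu\log N$. Adding a box in row $i\le M$ lowers $\phi$ by at least a constant times $W/(r_i(W+r_i))$. Since $\eta=(K_0-W)1$, formulas \eqref{birth} and \eqref{mu} give
\[
s\,\partial_s\E_\sigma\phi\gtrsim W\E_\sigma\mu\gtrsim\E_\sigma\phi/\log N\qquad(s\le1).
\]
Integrating from $s=1$ proves the claim.

\subsubsection{\textbf{Step 4: The range $s\le s_1$}}
Now $K=K_0+NT(w_1)$ with $w_1=w-w(0)$. Put $\Xi=(1-WK_0^{-1})1\in\mathcal Z$. Then $K_0\Xi=\eta$ and $\pi_0\Xi=\mu1$. By \eqref{mu}, the component of $\Xi$ in $Z_\lambda$ has squared norm at most $\mu(\lambda)\mathbb P_\sigma(\lambda)$. With $w_2=w_1/(z^{-1}-1)$ and $f=\Pi(z^{-1}w_2)$,
\begin{equation}\label{eta}
\eta=K\Xi-NT(w_2)(S^*-1)\Xi-N(\mu1)\otimes f .
\end{equation}
We bound the three terms in $\|\cdot\|_*$. The first is $O(N^{-39/80})$ by \eqref{moments}.

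For the second, apply $S^*$ to $K_0(1-\Xi)=W$. Using \eqref{basic}, \eqref{shift} and $S^*\eta=\zeta\eta$, we get
\[
(K_0+\ebar)S^*\Xi=S^*K_0(1-\mu)1=\zeta(1-\mu-\nabla\mu)K_0\Xi .
\]
So $S^*\Xi$ is obtained from $\Xi$ by multiplying each eigencomponent by $1+O(\mu+N^{-1})$. Hence $\|(S^*-1)\Xi\|^2\lesssim\E_\sigma[\mu(\mu+N^{-1})^2]$, and the second term is $O(N^{-37/80})$.

In the third term, \eqref{moments} lets us replace $\mu$ by $\bar\mu=\min(\mu,N^{-19/20})$ with negligible error. By \eqref{shift}, $(\bar\mu1)\otimes f=\bar\mu f+O(N^{-2})$, and $[\bar\mu,K]=N[\bar\mu,T(w_1)]$ has norm $O(N^{-1})$. Lemma [\ref{LWeg}] with $J=N^{1/5}$ gives $f=K\xi+O(N^{-1/10})$ with $\|\xi\|\lesssim N^{-3/5}$. So the third term is $O(N\cdot N^{-19/20}N^{-1/10})$.

We conclude that $\|\eta\|_*\lesssim N^{-1/20}$. Directly from \eqref{eta}, we also have $\|\eta\|_*\lesssim N(\E_\sigma\mu)^{1/2}$. By \eqref{birth},
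\[
|s\,\partial_sE|\lesssim\|\eta\|_*^2+Ns\|\eta\|_*.
\]
Use the first bound on $\|\eta\|_*$ when $\log(1/s)\le\log^3N$. Use the second bound and \eqref{moments} for smaller $s$. The total variation of $E$ on $(0,s_1]$ is $O(N^{-1/10}\log^3N)$.

\subsubsection{\textbf{Step 5: The limit $s\to0$}}
It remains to show that $E(Nw+\sigma)\to\sG(Nw)$ as $s\to0$ with $N$ fixed. Put $K'=L+T(Nw)$, so that $K=K'+T(\sigma)$.

We have $\eta=K_0\Xi$ with $\Xi\to0$. For any smooth real $u_1$, the operator $K+T(u_1)-K_0$ is bounded independently of $s$. Hence $(K+T(u_1)-i)^{-1}\eta\to0$. For $u_1$ of mean zero, conjugating by $\cU_{u_1}$ gives $(K-i)^{-1}(\Upsilon_{u_1}\otimes\eta)\to0$. Also $\|T(\sigma)z^j-\eta\|\to0$ for every $j$. Therefore
\[
(K-i)^{-1}(K-K')\xi\to0\qquad\text{for }\xi=\Upsilon_{u_1}\otimes z^j.
\]
These vectors span a core for $K'$, because their derivatives at $u_1=0$ span all polynomials. So $K\to K'$ in the strong resolvent sense.

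Vacuum expectations of products of the operators $\pi_0(y-K)^{-1}\pi_0$, for nonreal $y$, are the joint moments of the bounded variables $\Tu_\lambda(y-\hat u_0)$. These moments thus converge. By \eqref{arg}, the slope $f'_\lambda(\cdot-\hat u_0)$ converges in law, in the weak-$*$ topology, to the corresponding slope for $u=Nw$.

For $u=u_s$ and for $u=Nw$, the function in \eqref{Gdef} is
\[
y\mapsto-y+\int(u-|u|)\tfrac{dx}{2\pi}+\int_{-\infty}^y\big(1+f_\lambda'(t-\hat u_0)\big)dt,
\]
and the middle term is the same in both cases. It therefore suffices to show that the number of rows of $\lambda$ is tight as $s\to0$. Up to a phase, $\Upsilon_{Nw+\sigma}=\cU_\sigma\Upsilon_{Nw}$. Replace $\Upsilon_{Nw}$ by its part of degree at most $m$. The error is independent of $s$ and tends to $0$ as $m\to\infty$. The resulting vector is $\Upsilon_\sigma$ times a polynomial of degree at most $m$, so it involves only partitions with at most $M+m$ rows. This completes the proof. \qed

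\section{Local limits and pointwise fluctuations}\label{SProof}

\subsection{Proof of first and second main results}
We prove Theorems [\ref{T1}] and [\ref{T2}] together in Steps 1--4.

\subsubsection{\textbf{Step 1: Areas and normalization}}
The \textit{areas} of $u\in\cW_F$ are the numbers $\int_{I_j}|u|\frac{dx}{2\pi}$, where $I_j=(x_j,x_{j+1})$. Let $\Lambda\subset\mathbb R^{2g}$ be the lattice whose $j$th factor is $|\ve_2|\Z$ if $I_j\subset F$ and $\ve_1\Z$ otherwise. Fix smooth bumps $\omega_j$ supported inside $I_j$, with the sign of $p$ and area $1$. For $\theta\in\mathbb R^{2g}$ write $u^\theta=u+\sum\theta_j\omega_j$. In Proposition [\ref{PHeat}] choose $\chi_j'=(|\omega_{j-1}|-|\omega_j|)/2\pi$.

In \eqref{Gdef} take $\Phi(f)=e^{itf(0)}\Phi_0(f-f(0))$, with $\Phi_0$ continuous and $|\Phi_0|\le1$. We assume $t^2\log N\lesssim1$. Let $\epsilon_j$ be the sign of $p$ on $I_{j-1}$, and let $d_j=(\partial_{\theta_{j-1}}+\partial_{\theta_j})/2\pi$. The derivative $d_j$ fixes $\hat u_0$ and moves the centering in \eqref{Gdef} at rate $1/\pi$. So at $u^\theta$,
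\[
\partial_jE=\epsilon_j\big(d_j+\tfrac{it}\pi\big)\sG,\qquad\partial_j^2E=\big(d_j+\tfrac{it}\pi\big)^2\sG .
\]
Define $\cG=\sG/Z$, where
\[
Z(u)=\exp\Big(-\frac{i\ebar t}{2\pi}\sum_j\epsilon_j\big(\log\tfrac up\big)^\sharp(x_j)-\frac{\hbar t^2}{2\pi^2}\sum_j\log|u'(x_j)|\Big).
\]
We have $|Z|\asymp1$ for all symbols considered below.

Let $u(\tau)$ be a path in $\cW_F$ with constant areas. Then $\partial_\tau u=h'$, where $h$ vanishes to second order at each $x_j$. So Proposition [\ref{PHeat}] applies, with $q=\frac12\partial_\tau\log(u/p)$. The terms of \eqref{heat} which contain no $d_j$ add up to $(\partial_\tau\log Z)\sG$. Since $d_jZ=O(1/N)$, we obtain
\begin{equation}\label{heat2}
\partial_\tau\cG=\sum_j\Big(\big(\tfrac{2i\hbar t}\pi q(x_j)-\ebar\epsilon_jq^\sharp(x_j)\big)d_j+\hbar q(x_j)d_j^2\Big)\cG+O(N^{-1/5}).
\end{equation}

\subsubsection{\textbf{Step 2: Comparison of two symbols}}
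Fix a smooth, compactly supported probability density $\varrho$ on $\mathbb R^{2g}$, and put
\[
\overline\cG_N(w)=\int\cG\big((Nw)^{\sqrt N\theta}\big)\varrho(\theta)\,d\theta .
\]

\begin{lemma}\label{LCompare}
There is $\delta>0$ with the following property. Uniformly over $w,\tilde w$ in a bounded family in $\cW_F$ such that the areas of $Nw$ and $N\tilde w$ agree modulo $\Lambda$,
\[
\cG(Nw)-\cG(N\tilde w)=o(1),\qquad\overline\cG_N(w)-\overline\cG_N(\tilde w)=O(N^{-\delta}).
\]
\end{lemma}

\begin{proof}
Suppose first that the areas are equal, and use the linear path. The right side of \eqref{heat2} is $o(1)$ by \eqref{cap} and $t\to0$. For the average, integrate by parts once in $\theta$. The functions $\cG$ and $d_j\cG$ are bounded by \eqref{trivial}, and the coefficients in \eqref{heat2} have $\theta$-derivatives $O(1/N)$. So the sum in \eqref{heat2} averages to $O(N^{-1/2})$.

Next compare $u_{s_0}$ with $Nw$ in the setting of \S[\ref{SRows}], with $\operatorname{supp}\chi$ disjoint from the supports of the $\omega_j$. Follow $u_s$ with $\tau=-\log s$ from $s=s_0$ to $s=N^{-\delta_0}$. The norms in Proposition [\ref{PHeat}] are $O(s^{-C})$. So for small $\delta_0$, the error in \eqref{heat2} is $O(N^{-1/10})$ and \eqref{cap} holds uniformly. Here $q$ is supported in $\operatorname{supp}\chi$ and $|q|\lesssim\min(1,s/x^2)$. Thus $q(x_j)=0$ and $q^\sharp(x_j)=O(\sqrt s)$, which is integrable in $\tau$, and the argument above applies. At $s=N^{-\delta_0}$ we conclude by Proposition [\ref{PRows}] and $Z(u_s)=Z(Nw)(1+O(\sqrt s))$.

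So we may add $M|\ve_2|$, with $M\asymp N$, to the area of an arc of $F$. We may likewise add $M\ve_1$ to the area of a complementary arc. Indeed, $\rho_k\mapsto-\rho_k$ takes the model to the one with parameters $(-\ve_2,-\ve_1)$ and symbol $-u$, and it reflects profiles.

In general, fix a small $w_*\in\cW_F$ which is constant on an interval in each $I_j$ away from $\operatorname{supp}\omega_j$. By the first case, we may replace any symbol under consideration by the symbol $(Nw_*)^\theta$ with the same areas. By the second case, we may then raise one area. In $2g$ such steps we bring both area vectors to a common one.
\end{proof}

\subsubsection{\textbf{Step 3: Convergence of the averages}}
A bounded shift of $\theta$ changes $\overline\cG_N$ by $O(N^{-1/2})$. So the second bound of Lemma [\ref{LCompare}] holds without any condition on the areas.

For $N\le N'\le2N$, average $\cG((N'w)^{\sqrt N\theta+\sqrt{N'}\theta'})$ against $\varrho(\theta)\varrho(\theta')$. The result is an average of values of $\overline\cG_N$ over a bounded family. It is also such an average of values of $\overline\cG_{N'}$. Hence $\overline\cG_{N'}(w)-\overline\cG_N(w)=O(N^{-\delta})$. Summing over dyadic scales,
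\[
|\overline\cG_N(w)-\overline\cG_n(w)|\lesssim n^{-\delta}\qquad(n\le N,\ t^2\log N\lesssim1).
\]
At $t=0$ this gives a limit which does not depend on $w\in\cW_F$. It is a positive normalized functional of $\Phi_0$, and the space of $1$-Lipschitz functions vanishing at $0$ is compact. So the limit equals $\E\Phi_0(\bH_F)$ for a random function $\bH_F$ with a unique law. For $t=t_0/\sqrt{\log N}$, let $N\to\infty$ and then $n\to\infty$. This shows that $\overline\cG_N(w)$ has the same limit.

\subsubsection{\textbf{Step 4: Removing the average}}
Let $w=v-c$ and $t=t_0/\sqrt{\log N}$. By Lemma [\ref{LCompare}], the function $\theta\mapsto\cG((Nw)^\theta)$ is $\Lambda$-periodic up to $o(1)$, uniformly for $|\theta|\lesssim\sqrt N$. So its mean over any fixed fundamental box of $\Lambda$ tends to $\E\Phi_0(\bH_F)$. Put
\[
\varphi_N(y)=Z(Nw)^{-1}\,\E_{Nv}\Big[e^{it(f_\lambda(Nc)-N\mathbf f(c))}\,\Phi_0\big(f_\lambda(Nc+y+\cdot)-f_\lambda(Nc+y)\big)\Big].
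\]
For bounded $\theta$, \eqref{cap} lets us replace $\mathbb P_{(Nw)^\theta}$ by $\mathbb P_{Nw}$ at a cost $o(1)$. The phase changes by $O(t)$. What remains is the shift of the window by $-\sum_j\theta_j\int\omega_j\frac{dx}{2\pi}=\sum_j\epsilon_j\theta_j$. Thus
\[
\cG((Nw)^\theta)=\varphi_N\Big(\sum_j\epsilon_j\theta_j\Big)+o(1).
\]
The $\varphi_N$ are bounded and equicontinuous, and every limit point is invariant under $\ve_1\Z+\ve_2\Z$. If $\alpha$ is irrational, a limit point is therefore the constant $\E\Phi_0(\bH_F)$. If $\alpha$ is rational, it is $\varpi$-periodic with this mean. In both cases $\E\varphi_N(y+U)\to\E\Phi_0(\bH_F)$ for every $y$.

At $t_0=0$ this proves \eqref{local} and the stationarity of increments. Since $Z(Nw)\to\exp(-g\hbar t_0^2/\pi^2)$, general $t_0$ gives Theorem [\ref{T2}]. \qed

\section{Distinct universality classes}\label{SClasses}

\noindent By Theorem [\ref{T1}], we may study $\bH_F$ through the symbol $u=Np$ of \eqref{pdef}. In this section $R$ is a large parameter, and constants do not depend on it. For a polynomial $a$, let $\bar a$ denote the polynomial with conjugate coefficients. We identify a matrix $(A_{jk})_{j,k\ge0}$ with the series $\sum A_{jk}z^jz'^k$. By \eqref{pdef}, the matrix
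\[
G_0(z,z')=\frac1{c_F\,a_-(z)\,\bar a_+(z')\,(1-zz')}
\]
satisfies $T(p)G_0=G_0T(p)=1$.

\subsection{A local law}

\begin{lemma}\label{LLocal}
Let $f$ be a polynomial, let $N\ge R^3$ and $|y-iR|\le R/2$, and write $\xi=(K-y)^{-1}f=\sum_j\xi_j\otimes z^j$. Then for each fixed $j$,
\[
\|\xi\|^2\lesssim(NR)^{-1},\qquad\|N\xi_j-(G_0f)_j\|\lesssim R^{-1}.
\]
The same holds near $-iR$ with $G_0^*$ in place of $G_0$.
\end{lemma}

\begin{proof}
Choose a trigonometric polynomial $m\ge0$ which equals $1$ at the zeros of $a_+$, equals $0$ at the zeros of $a_-$, and has $m'=0$ at all of them. Let $X=(N\xi_j)_{j\le J}$ with $J$ fixed and large. Put $\epsilon=(1+|X|)/R$, and let $d=|X-G_0f|$, computed on the coordinates $j\le J$. The part of $X$ orthogonal to the vacuum $1\in\cF$ has norm at most $d$.

\textit{A priori bounds.} From $\im y\,\|\xi\|^2=\im\la f,\xi\ra$ we get $N\|\xi\|^2\lesssim\epsilon$. Since $[\cD,K]=NT(Dp)$ is bounded, $\|\cD\xi\|\lesssim(1+N\|\xi\|)/R$. Using $NT(p)\xi=f+y\xi-L\xi$ and $N\geq R^3$, we deduce
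\begin{equation}\label{apriori}
\la\xi,(1+\cD)\xi\ra\lesssim\epsilon^2,\qquad N\|\xi\|\,\|T(p)\xi\|\lesssim\epsilon^2 .
\end{equation}
Let $\Gamma=\pi_0LS$. Its range is orthogonal to $1$, and $\|\Gamma\xi'\|\lesssim\|(1+\cD)^{1/2}\xi'\|$ for all $\xi'$ by \eqref{basic}. We have
\[
(L\xi)_j=\Gamma S^{*(j+1)}\xi+\ebar j\xi_j+\sum_{k=1}^j\rho_{-k}\xi_{j-k}.
\]
So $X$ solves the recurrence $T(p)X=f$ up to an error $O(\epsilon)$, whose vacuum component is $O(R|X|/N)=O(\epsilon/R)$. The leading coefficient of this recurrence is nonzero. Hence $X$ differs from an exact $\cF$-valued solution $X^\circ$ by an error with the same two bounds.

\textit{A flux inequality.} Consider
\[
\mathcal Q(X)=\im\la T(m)N\xi,\,T(p)N\xi-f\ra=N\im\la T(m)\xi,(y-L)\xi\ra .
\]
The middle expression depends only on $X$, because $[T(m),T(p)]$ is a finite matrix. On the right, the term with $y$ is nonnegative. By \eqref{basic},
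\[
[L,S^k]=k\ebar S^k+\sum_{i+j=k-1}S^i\Gamma S^j.
\]
So the term with $L$ is $O(N|\la\xi,T(m')\xi\ra|+d\epsilon)$. As $p$ divides $m'$, the operator $T(m')$ is $T(m'/p)T(p)$ plus a finite matrix. By \eqref{apriori}, $\mathcal Q(X)\ge-C(\epsilon^2+d\epsilon)$. Treating the vacuum component and its complement separately, we also have $\mathcal Q(X^\circ)=\mathcal Q(X)+O(\epsilon^2+d\epsilon)$.

\textit{The flux of an exact solution.} The solutions of the recurrence are $G_0f+n/(a_+a_-)$ with $\deg n<g$. Up to a polynomial, such a solution is $\sum_j\gamma_j(1-e^{-ix_j}z)^{-1}$ with $\gamma_j\in\cF$. To compute $\mathcal Q$, replace $e^{-ix_j}$ by $e^{-ix_j-t}$ and let $t\downarrow0$. The $j$th term then has squared norm asymptotic to $\|\gamma_j\|^2/2t$. Modulo polynomials, $T(m)$ and $T(p)$ multiply it by $m(x_j-it)$ and $p(x_j-it)$. Cross terms vanish in the limit, so
\[
\mathcal Q(X^\circ)=-\frac12\sum_jm(x_j)p'(x_j)\|\gamma_j\|^2 .
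\]
Only the zeros of $a_+$ contribute, and $p'>0$ there. The series $G_0f$ has no poles at these $g$ points, so the corresponding $\gamma_j$ determine $n$. It follows that $d^2\lesssim\epsilon^2+d\epsilon$, so $d\lesssim\epsilon$. Since $|X|\le C+d$, we get $\epsilon\lesssim1/R$ for large $R$. Near $-iR$, exchange the roles of $a_+$ and $a_-$.
\end{proof}

\subsection{Proof of third main result}
Condition on $U$, and let $y=U+iR$ and $G=(K-y)^{-1}$. Functions of $\lambda$ are now transported by $\cU_u^*$. Define functions $\mathsf T$ and $X$ of $\lambda$ by
\[
\mathsf T=-c_FN\,\Tu_\lambda(y-\hat u_0)=1+X/R,\qquad\text{so that}\qquad \mathsf T\pi_0=c_FN\pi_0G\pi_0.
\]
By Lemma [\ref{LLocal}], $\E|X|^2\lesssim1$. We have $\arg(1/c_F)=\pi-|F|/2$. By \eqref{arg} and Theorem [\ref{T1}], the variable in Theorem [\ref{T3}] is the limit in law of $\frac2\pi R\arg\mathsf T$ as $N\to\infty$. It therefore suffices to show that, as $N\to\infty$ and then $R\to\infty$, $X$ tends to a rotation invariant complex Gaussian with $\E|X|^2=g\hbar/4$.

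\subsubsection{\textbf{Step 1: Resolvents with an insertion}}
For $\phi\in C_c^\infty(\mathbb C)$ let $O=\phi(X)$ and $Y=\nabla O$. By \eqref{ratio} and Taylor's formula,
\begin{equation}\label{Ytaylor}
Y=\hbar R\big(\partial\phi(X)\,G^2+\bar\partial\phi(X)\,G^{*2}\big)+O(|G|^2).
\end{equation}
In particular $|Y|\lesssim|G|$. Define the matrix $A_\phi(y')_{jk}=N\la z^j,O(K-y')^{-1}z^k\ra$. By \eqref{shift} and Lemma [\ref{LLocal}],
\begin{equation}\label{move}
O^*z^j=(O^*1)\otimes z^j+O((NR)^{-1/2}).
\end{equation}
The same lemma then gives, entry by entry,
\begin{equation}\label{Aphi}
A_\phi(y')=\E[\phi]\,G_0+O(R^{-1}),\qquad A_\phi(\bar y')=\E[\phi]\,G_0^*+O(R^{-1})
\end{equation}
for $|y'-iR|\le R/2$. By Cauchy's estimates, the $k$th derivatives of $A_\phi$ near $y$ and $\bar y$ are $O(R^{-k-1})$.

Put $B=R\,(A_\phi(y)-\E[\phi]G_0)$. Its entries are $O(1)$, and $c_FB_{00}=\E[X\phi]$. From $NT(p)=(K-y)+(y-L)$, \eqref{move} and $\|Gz^k\|\lesssim N^{-1/2}$, we get
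\begin{equation}\label{homog}
T(p)B\to0,\qquad BT(p)\to0\qquad(N\to\infty,\ R\text{ fixed}).
\end{equation}

\subsubsection{\textbf{Step 2: A linearized loop equation}}
The Schur complement formula, \eqref{basic} and \eqref{shift} give
\[
OG=S(O+Y)(K+\ebar-y)^{-1}S^*+c_FN\,G\pi_0\,O\mathsf T^{-1}\pi_0G .
\]
Take $N$ times the matrix elements between $z^j$ and $z^k$. We evaluate each term up to $O(R^{-2})$.

The term with $O$ gives $zz'A_\phi(y-\ebar)$, which we may replace by $zz'A_\phi(y)$.

In the term with $Y$, use \eqref{Ytaylor} and $G^{*2}G=(G-G^*)/(2iR)^2-G^{*2}/(2iR)$. The pure powers $G^3$ and $G^{*2}$ give derivatives of matrices \eqref{Aphi}, and so are negligible. What remains is
\[
R^{-1}\gamma\,zz'(G_0-G_0^*),\qquad\gamma=-\tfrac\hbar4\E[\bar\partial\phi].
\]

The last term is $c_F\la N\pi_0G^*z^j,\,O\mathsf T^{-1}N\pi_0Gz^k\ra$. By Lemma [\ref{LLocal}], both vectors are within $O(1/R)$ of multiples of $1$. On the support of $O$, $\mathsf T=1+O(1/R)$. So we may expand to first order in these three deviations. Their first-order contributions are given by $B_{j0}$, $B_{0k}$ and $B_{00}$.

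The terms of order zero cancel, because $(1-zz')G_0(z,z')=c_FG_0(z,0)G_0(0,z')$. Let $N\to\infty$ and then $R\to\infty$, along subsequences on which the law of $X$ and the entries of $B$ converge. In terms of $C(z,z')=c_F\,a_-(z)\bar a_+(z')B(z,z')$, the terms of order $1/R$ give
\begin{equation}\label{loop}
(1-zz')C(z,z')=C(z,0)+C(0,z')-C(0,0)+\frac{\gamma\,zz'}{1-zz'}\Big(1-\frac{\Theta(z)}{\Theta(1/z')}\Big),
\end{equation}
where $\Theta=a_-/a_+$. To put the last term in this form we used that $p$ is real.

\subsubsection{\textbf{Step 3: Counting the arcs}}
By \eqref{homog}, the limit of $B$ is $n(z,z')/(a_+a_-(z)\,\bar a_+\bar a_-(z'))$, where $n$ has degree less than $g$ in each variable. So $C=c_Fn/(a_+(z)\bar a_-(z'))$, and \eqref{loop} is an identity of rational functions. Setting $z'=1/z$ gives
\[
C(z,0)+C(0,1/z)-C(0,0)=\gamma z\Big(\frac{a_+'(z)}{a_+(z)}-\frac{a_-'(z)}{a_-(z)}\Big).
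\]
The function $C(z,0)$ vanishes at infinity and has poles only at the $g$ zeros $z_i$ of $a_+$. At these points $C(0,1/z)$ is regular. Hence $C(z,0)=\gamma\sum_iz_i/(z-z_i)$, and $C(0,0)=-g\gamma$. That is, every limit law $\nu$ of $X$ satisfies
\[
\int X\phi\,d\nu=\frac{g\hbar}4\int\bar\partial\phi\,d\nu\qquad\text{for all }\phi\in C_c^\infty(\mathbb C).
\]
This says that the distribution $e^{4|X|^2/g\hbar}\nu$ is holomorphic. It is also real, so it is constant. Thus $\nu$ is the required Gaussian. \qed

\section{Comments and comparison with previous results}\label{SComments}

\subsection{Jack measures}
The limit theorems of Moll \cite{Mo} concern polynomial test functions of the rescaled profile. For related global results see Do{\l}\k{e}ga--F\'eray \cite{DF} and Cuenca--Do{\l}\k{e}ga--Moll \cite{CDM}. The ribbon paths of \cite{Mo} expand vacuum expectations of powers of $K$. Xu \cite{Xu} carried such expansions to the edge. In the bulk we use instead the spectral projections of $K$ and the shift relation \eqref{shift}. We know of no earlier local limit theorem for a disconnected Fermi sea with $\alpha\ne1$.

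\subsection{Schur and Plancherel measures}
At $\alpha=1$, Theorem [\ref{T1}] agrees with \cite{BOO,Jo,Ok}, which identify the descending steps of $\bH_F$ with the determinantal process in the introduction. For Plancherel measures, the pointwise central limit theorem is due to Bogachev--Su \cite{BS}.

\subsection{$\beta$-ensembles}
For special specializations, Jack measures are discrete $\beta$-ensembles \cite{BGG,DGGN}. The global behavior of these ensembles is studied in \cite{BGG,BoGG}, and their rigidity and edge universality in Guionnet--Huang \cite{GH}. For continuous ensembles, the bulk limit was constructed by Valk\'o--Vir\'ag \cite{VV} and Killip--Stoiciu \cite{KS}. Its universality was proved by Bourgade--Erd\H{o}s--Yau \cite{BEY}, and Bourgade--Huang \cite{BH} characterized it by loop equations for rational $\beta$. There the regular bulk has a single universality class, in contrast with Theorem [\ref{T3}].

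\subsection{Sources of the method}
Comparing local statistics along a deformation is in the spirit of the transport method of Shcherbina \cite{Sh} and Bekerman--Figalli--Guionnet \cite{BFG}. That method compares a model with one whose limit is already known, while here \S[\ref{SRows}] also yields existence. For free fermions, a Lorentzian pulse of quantized area creates particles and no holes \cite{KKL}. The positivity in \eqref{mu} is the analog of this fact. For $w=0$, formula \eqref{birth} describes a Jack growth process of the kind studied in \cite{GS}. Lemma [\ref{LLocal}] is a positive commutator argument in the style of Mourre \cite{Mou}. Deriving Gaussian fluctuations from a linearized loop equation goes back to Johansson \cite{Jo98}.

\subsection{Open questions}
We do not give formulas for the correlation functions of $\bH_F$ when $\alpha\ne1$. We also do not determine how much of $F$, beyond $|F|$ and $g$, can be recovered from the law of $\bH_F$. Critical values of $v$ and distinct specializations $v^{\rm out}\ne v^{\rm in}$ are not treated here.

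\end{document}
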